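\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\pr}{\mathbf P}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Differential transcendence for a walk in the octant]
{Differential transcendence of the Kreweras walk in the octant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the walk with steps $(1,1,1)$, $(-1,0,0)$, $(0,-1,0)$, $(0,0,-1)$, killed at its exit from the octant. The group of this walk is finite, and its planar version has an algebraic generating function. We prove that in dimension three, and in every higher dimension, the generating function satisfies no algebraic differential equation, linear or not, in any of its variables. The proof is based on the monodromy of the harmonic function of the killed walk, regarded as a function of the step probabilities.
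\end{abstract}
\maketitle

\section{Introduction and the main result.}
Let $X(1),X(2),\ldots$ be independent random vectors which take the values
$$
(1,1,1),\quad(-1,0,0),\quad(0,-1,0),\quad(0,0,-1)
$$
with probabilities $x_1,x_2,x_3,x_4$. Their partial sums form the three-dimensional \emph{Kreweras walk}. For $y\in\mathbb Z_+^3=\{0,1,\ldots\}^3$ put
$$
\tau_y=\inf\{n\ge1:\ y+X(1)+\cdots+X(n)\notin\mathbb Z_+^3\},\qquad\tau=\tau_0.
$$
In a ballot with four candidates, $\{\tau>n\}$ is the event that nobody overtakes the first candidate during the first $n$ votes.

The behaviour of $\tau_y$ is governed by a positive harmonic function of the killed walk. If the drift is zero then $\pr(\tau_y>n)\sim\varkappa V(y)n^{-p/2}$. This is a theorem of Denisov and Wachtel \cite{DW15,DW19}. Their construction of $V$ in \cite{DW19} covers all convex cones, and one of its motivations was the enumeration of paths in orthants. If $x_1>\max(x_2,x_3,x_4)$ then the part of $V$ is played by $\pr(\tau_y=\infty)$, see \cite{Du14}. In both cases the harmonic function is obtained as a limit, and one would like to know whether such quantities can be computed.

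This question is made precise by means of the series
$$
Q(z_1,z_2,z_3;t)=\sum q(i,j,k;n)z_1^iz_2^jz_3^kt^n,
$$
where $q(i,j,k;n)$ counts the paths of length $n$ from $0$ to $(i,j,k)$ inside the octant. A function is \emph{D-algebraic} in a variable $v$ if it satisfies a non-trivial polynomial relation involving the variables, the function and its derivatives in $v$. Otherwise it is \emph{differentially transcendental} in $v$. It is \emph{D-finite} if there is a relation linear in the function and its derivatives for every variable.

For walks with small steps in the quadrant the answer is known. The series is D-finite if and only if a certain group attached to the steps is finite, see \cite{BMM10,KR12,BRS14} and the account in \cite{BBKM16}. Nine models with an infinite group are still D-algebraic \cite{BBR21}, and differential transcendence of the other non-singular ones was proved in \cite{DHRS18}. The planar Kreweras walk is as explicit as one can hope for: its series is algebraic \cite{Kr65,Ge86,BM05}.

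The three-dimensional Kreweras walk also has a finite group, of order $24$. Bostan, Bousquet-M\'elou, Kauers and Melczer \cite{BBKM16} found no linear equation for it and asked whether it is D-finite. Numerical values of the exponent $p$ suggest that it is not, see \cite{BKY16,BPRT20,DS20}. However, even the irrationality of $p$ would not exclude non-linear equations, as the nine planar models show. The Galois-theoretic method of \cite{DHRS18} does not apply either, because it needs an infinite group. Our {\it main aim} is to exclude all algebraic differential equations.

\begin{theorem}\label{thm:main}
The series $Q(z_1,z_2,z_3;t)$ is differentially transcendental in each of its four variables. Furthermore, $\pr(\tau=\infty)$, considered as a function of small $x_2,x_3,x_4$, is differentially transcendental in each of these three variables.
\end{theorem}

In particular, the question of \cite{BBKM16} has a negative answer. We know of no earlier orthant model which has a finite group and is not D-algebraic.

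The proof concerns the function $H_0=x_1\pr(\tau=\infty)$ on the surface $x_1x_2x_3x_4=T$. In Section~\ref{sec:transfer} we describe its analytic continuation by an integral transform, whose iteration produces functions $H_1,H_2,\ldots$. In Section~\ref{sec:indep} we show that any given number of them are linearly independent for small $T$. In Section~\ref{sec:proof} we find two loops with unipotent monodromy. Their powers depend polynomially on the exponents. Together with the linear independence, this turns the branches of $H_0$ into algebraic families of arbitrarily large dimension, and no differential equation has that many solutions.

The use of Cauchy integrals on the kernel curve goes back to \cite{FIM}, and the use of the symmetries of the kernel to \cite{FIM,BM05}. The stabilisation argument in Section~\ref{sec:proof} is borrowed from the theory of algebraic groups \cite[I.2.2]{Bo91}. We also need two results on subanalytic functions, which are stated in Subsection~\ref{sub:constr}.

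Theorem~\ref{thm:main} has the following consequences.

\begin{corollary}\label{cor:exit}
If $x_2,x_3,x_4$ are algebraically independent over $\mathbb Q$, and thus for almost every choice of the probabilities, the series $\sum_n\pr(\tau>n)s^n$ is differentially transcendental.
\end{corollary}

\begin{corollary}\label{cor:dim}
For every $d\ge3$ consider the paths from $0$ in $\mathbb Z_+^d$ whose steps are $(1,\ldots,1)$ and the negatives of the basis vectors. Their generating function is differentially transcendental in each of its $d+1$ variables.
\end{corollary}

We make no claim about particular specialisations, such as $Q(0,0,0;t)$ or the exit time of the walk with zero drift.

\section{Preliminary results}
Throughout, $x=(x_1,\ldots,x_4)$ satisfies $x_1+\cdots+x_4=1$, and $T=x_1x_2x_3x_4$.

\subsection{The level surfaces.}
Fix $T\in(0,1/256)$. The positive vectors $x$ with this product form a compact analytic surface $\Sigma$. Each coordinate varies on $\Sigma$ between the roots $c_-<1/4<c_+$ of $c(1-c)^3=27T$ in $(0,1)$. Put $d_\pm=(1-c_\pm)/3$. The chamber
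$$
C=\{x\in\Sigma:\ x_1\ge x_2\ge x_3\ge x_4\}
$$
is a triangle, and two of its vertices are
$$
v_-=(d_-,d_-,d_-,c_-),\qquad v_+=(c_+,d_+,d_+,d_+).
$$
A function on $C$ is called analytic at a boundary point if it extends analytically to a neighbourhood in $\Sigma$. If $f$ is analytic along the side $x_j=x_{j+1}$, we write $\sigma_jf$ for the function obtained by exchanging these two variables near that side and continuing into $C$.

If one coordinate equals $b\in(c_-,c_+)$ then the other three are the roots of
$$
\varphi_b(y):=y(1-b-y)+\frac{T}{by}=\zeta,
$$
where $\zeta$ is their second elementary symmetric function. On $(0,\infty)$ the function $\varphi_b$ falls from $+\infty$ to a local minimum $\zeta^-(b)>0$, rises to a local maximum $\zeta^+(b)$ and falls to $-\infty$. So there are three positive roots for $\zeta\in I(b):=[\zeta^-(b),\zeta^+(b)]$, and one for all other real $\zeta$. At $\zeta^-$ the two smaller roots coincide, and they exceed $b$ exactly when $b<d_+$. At $\zeta^+$ the two larger roots coincide, and they exceed $b$ exactly when $b<d_-$. Near $b=c_\pm$, symmetric holomorphic functions of $\zeta^+(b),\zeta^-(b)$ are holomorphic in $b$, and $(\zeta^+-\zeta^-)^2$ has a zero of order three.

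Let $\Lambda=\{(b,\zeta):c_-<b<c_+,\ \zeta\in I(b)\}$. Listing the three roots in decreasing order, followed by $b$, we embed $\Lambda$ in $\Sigma$, and analyticity on $\Lambda$ refers to this embedding. A function is \emph{even} at $\zeta^\pm$ if it is analytic there in $(b,\zeta)$, and \emph{odd} if it is such a function times $\sqrt{|\zeta-\zeta^\pm|}$. According to the rank of $b$, the set $\Lambda$ consists of four copies of $C$. Hence a function $F$ on $\Lambda$ gives four functions on $C$,
$$
F_j(x)=F(x_j,\zeta_j(x)),\qquad\zeta_j(x)=\sum_{k<l;\ k,l\ne j}x_kx_l.
$$

This description is invariant under the formal substitution which reverses the order of the coordinates, exchanges the signs $\pm$ in $c_\pm,d_\pm,v_\pm,\zeta^\pm$ and reverses the direction of the $\zeta$-axis. We call the result of this substitution the \emph{mirror} of a statement. Thus $j$ becomes $5-j$, and $\sigma_1$ becomes $\sigma_3$.

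We say that a function $H$ on $C$ is \emph{admissible} if
\begin{enumerate}
\item[(i)] it is analytic on $C\setminus\{v_-\}$, $\sigma_1H=-H$ and $\sigma_2H=\sigma_3H=H$;
\item[(ii)] near $v_-$ one has, with $b=x_4$ and $\zeta=\zeta_4(x)$,
\begin{equation}\label{adm}
H=\sqrt{\zeta^+-\zeta}\;\Phi(b,\zeta^+,\zeta),\qquad
\Phi(b,\xi,\zeta)=\int_\Gamma\frac{h(b,\eta)\,d\eta}{\sqrt{\eta-\xi}\,(\eta-\zeta)}.
\end{equation}
\end{enumerate}
Here $\Gamma$ is a finite union of compact arcs which avoid the point $\zeta^\pm(c_-)$. On each arc a branch of the root is fixed, and $h$ is continuous and holomorphic in $b$ near $c_-$. A function with the mirror properties is called \emph{coadmissible}.

\subsection{An integral representation for the harmonic function.}
Put
$$
B(w,y,z)=\sum_{n\ge0}\ \sum_{0\le j,k\le n}q(0,n-j,n-k;2n+j+k)\,w^{n+1}y^jz^k.
$$
At most $2\cdot256^n$ paths in the octant have $n$ diagonal steps. Therefore $B$ converges and
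\begin{equation}\label{B.bound}
|B|\le4|w|\quad\text{if}\quad|w|\max(1,|y|)\max(1,|z|)\le2^{-9}.
\end{equation}
Splitting $\{\tau<\infty\}$ according to the last step, we get
$$
x_1\pr(\tau=\infty)=A(x)-B(x_1x_2,x_3,x_4),
$$
where
$$
A(x)=x_1-B(x_1x_3,x_2,x_4)-B(x_1x_4,x_2,x_3).
$$
Near $(1,0,0,0)$ the function $x_1\pr(\tau=\infty)$ is thus holomorphic and symmetric in $x_2,x_3,x_4$. We denote it by $H_0$. Near $(0,1,0,0)$ we have $\tau<\infty$ a.s. Writing $\check x=(x_2,x_1,x_3,x_4)$, we conclude that, near $(1,0,0,0)$,
\begin{equation}\label{H.A}
B(x_1x_2,x_3,x_4)=A(\check x),\qquad H_0(x)=A(x)-A(\check x).
\end{equation}
Note that $A$ is holomorphic along the whole segment joining these two points.

\begin{lemma}\label{lem:base}
There are $b_0>0$, $\varrho>1$ and a function $\Phi_0(b,\theta,\xi,\zeta)$, holomorphic for $|b|<2b_0$, $|\theta|<1$, $|\xi|,|\zeta|<\varrho$, such that near $(1,0,0,0)$
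\begin{equation}\label{H0}
H_0=\sqrt{\zeta^+-\zeta}\;\Phi_0(b,T/b,\zeta^+,\zeta),\qquad b=x_4,\ \zeta=\zeta_4(x).
\end{equation}
The function $\Phi_0$ is an integral as in \eqref{adm} over $|\eta|=\varrho$, with $h$ holomorphic in $(b,\theta)$, and $\Phi_0=2$ for $b=0$.
\end{lemma}

\begin{proof}
Fix a small $\delta$ and a large $\varrho$, and then let $b$ and $\theta=T/b$ be small. We regard $x_1,x_2,x_3$ as the roots of $y^3-(1-b)y^2+\zeta y-\theta$. For $|\zeta|\le2\delta$ the function $H_0$ is holomorphic in $\zeta$, being symmetric in $x_2,x_3$. For $|\zeta|\ge\delta$ the root $x_3=O(\theta/\zeta)$ is separated from the other two, and $(x_1-x_2)^2/(\zeta^+-\zeta)$ is holomorphic and non-zero. By \eqref{H.A}, $H_0=h_1+h_2$, where
\begin{align*}
h_1&=x_1-x_2-B(x_1b,x_2,x_3)+B(x_2b,x_1,x_3),\\
h_2&=-B(x_1x_3,x_2,b)+B(x_2x_3,x_1,b).
\end{align*}
Both functions are antisymmetric in $x_1,x_2$. In view of \eqref{B.bound}, $h_1/\sqrt{\zeta^+-\zeta}$ is holomorphic for $\delta\le|\zeta|\le\varrho$. Since $x_1x_2x_3=\theta$, the function $h_2/\sqrt{\zeta^+-\zeta}$ is holomorphic for all $|\zeta|\ge\delta$ and is $O(1/\zeta)$. So $h_2$ does not contribute to the Cauchy formula, and \eqref{H0} holds with
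$$
\Phi_0=\frac1{2\pi i}\int_{|\eta|=\varrho}\frac{h_1(\eta)\,d\eta}{\sqrt{\xi-\eta}\,(\eta-\zeta)}.
$$
On this circle $h_1$ is holomorphic for all $|\theta|<1$ and small $b$. For $b=0$ the ratio $(x_1-x_2)/\sqrt{\xi-\eta}$ is holomorphic outside the circle and tends to $2$ at infinity. This gives $\Phi_0=2$.
\end{proof}

Choose $T_0$ so small that $d_+<b_0$ for $T<T_0$. For such $T$ formula \eqref{H0} continues $H_0$ to the whole of $C$, and shows that $H_0$ is admissible. The relation $\sigma_3H_0=H_0$ is inherited from the neighbourhood of $(1,0,0,0)$. From now on $T<T_0$.

\subsection{Consequences of a differential equation.}
The elementary symmetric functions $e_2,e_3$ of $x$ are coordinates in the interior of $C$.

\begin{lemma}\label{lem:trdeg}
If Theorem~\ref{thm:main} is false, then there is $r$ with the following property. For all but finitely many $T$, the partial derivatives of $H_0|_C$ of all orders generate a field of transcendence degree at most $r$ over $\C(e_2,e_3)$.
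\end{lemma}

\begin{proof}
We begin with a general remark. Let $\delta_1,\ldots,\delta_k$ be linearly independent vector fields with algebraic coefficients whose span is closed under commutators. Let $f$ satisfy an algebraic differential equation of minimal order $r_j$ along each $\delta_j$. Then $\delta_j^{r_j}f$ is algebraic over derivatives of lower order. Differentiating and commuting, we see that the same is true for every derivative which contains $\delta_j$ at least $r_j$ times. So all derivatives of $f$ along these fields generate a field of transcendence degree at most $r_1\cdots r_k$.

Let $Q$ be D-algebraic in $v\in\{t,z_2,z_3\}$. Dividing the equation by a power of $z_1$ and putting $z_1=0$, we see that the same holds for
$$
t^2z_2z_3\,Q(0,z_2,z_3;t)=B(x_1x_2,x_3,x_4),\qquad t=T^{1/4},\ z_2=\frac t{x_3},\ z_3=\frac t{x_4}.
$$
The coordinates $t,z_2,z_3$ take the same values at $x$ and $\check x$. By \eqref{H.A}, $A$ satisfies this equation near $(0,1,0,0)$, and by analytic continuation also near $(1,0,0,0)$. Hence $H_0=A(x)-A(\check x)$ is D-algebraic in $v$.

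If $Q$ is D-algebraic in one of the $z_j$ then, by symmetry, it is so in $z_2$ and $z_3$. The two corresponding fields span the tangent planes of the surfaces $T={\rm const}$. If $Q$ is D-algebraic in $t$, then $H_0$ is D-algebraic along the field $t\partial_t$, whose linear part at $(1,0,0,0)$ is $2x_2\partial_2+x_3\partial_3+x_4\partial_4$. Permuting $x_2,x_3,x_4$, we obtain three independent fields with this property. Symmetry also gives three such fields if $\pr(\tau=\infty)$ is D-algebraic in one of $x_2,x_3,x_4$.

In all cases the remark shows that $H_0$ is D-algebraic in $e_2$ and in $e_3$ over $\C(e_2,e_3,T)$. These two equations remain non-trivial for all but finitely many values of $T$, and it remains to apply the remark once more.
\end{proof}

\subsection{Constructible functions.}\label{sub:constr}
A real function is \emph{constructible} if it is a polynomial in globally subanalytic functions and in logarithms of positive globally subanalytic functions. We use the following two facts.
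\begin{itemize}
\item If $f(x,y)$ is constructible and integrable in $y$ for every $x$, then $\int f(x,y)\,dy$ is constructible (Cluckers and Miller \cite{CM11}).
\item The globally subanalytic functions are those given piecewise by finite compositions of field operations, roots and restrictions of analytic functions to compact cubes. There are finitely many pieces, and they are described by the signs of such compositions (van den Dries, Macintyre and Marker \cite[Section 2]{DMM94}).
\end{itemize}
Let $\mathcal C$ be the union of the interiors of the chambers $C$ over $T<T_0$. By \eqref{H0}, $H_0$ is globally subanalytic on $\mathcal C$. For an integer $k\ge1$ define $u_1,u_2,u_3>0$ by
$$
u_1^k=\frac{x_3}{x_2},\qquad u_2^k=\frac{x_4}{x_3}\Big(\frac{x_2}{x_3}\Big)^k,\qquad u_3^k=x_2\Big(\frac{x_3}{x_4}\Big)^k.
$$

\begin{lemma}\label{lem:puiseux}
For any finite family of constructible functions on $\mathcal C$ there is $k$ such that, for small $u_1,u_2,u_3$, each of them is a polynomial in $1/u_j$ and $\log u_j$ whose coefficients are convergent power series in $u_1,u_2,u_3$.
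\end{lemma}

\begin{proof}
Let $\mathcal P_k$ be the ring of such expressions without logarithms. It is contained in $\mathcal P_{k'}$ if $k$ divides $k'$. In a non-zero element of $\mathcal P_k$ choose the monomial with the smallest exponent of $u_3$, then of $u_2$, then of $u_1$. For large $k'$ the element is this monomial times a power series in the new variables with a non-zero constant term. Consequently, every element of $\bigcup_k\mathcal P_k$ has eventually a constant sign, and this union is closed under field operations, roots and restricted analytic functions. Therefore it contains all globally subanalytic functions. The same factorisation takes care of their logarithms.
\end{proof}

\section{Analytic continuation of the harmonic function}\label{sec:transfer}
In this section $T$ is fixed and $H$ is admissible. Define $F$ on $\Lambda$ by
$$
F_1=-H,\qquad F_2=F_3=F_4=H.
$$
By (i), $F$ is analytic except at the point $P=(d_-,\zeta^+(d_-))$. It is even at $\zeta^-$. At $\zeta^+$ it is odd for $b<d_-$ and even for $b>d_-$.

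Put $p(b)=\varphi_b(c_-)$. For $\zeta^+(b)<\eta<p(b)$ let $a\in(c_-,1/4)$ be the positive root of $\varphi_b(a)=\eta$, and let $\tilde\eta=\varphi_a(b)$. The pairs $(b,\eta)$ and $(a,\tilde\eta)$ describe the same unordered quadruple. This quadruple is not positive, so $\tilde\eta\notin I(a)$. Looking at the end point $\eta=\zeta^+(b)$, we find that $\tilde\eta>\zeta^+(a)$ if $b<d_-$, and $\tilde\eta<\zeta^-(a)$ if $b>d_-$. In the second case we prolong $F$ to these $\eta$ by
\begin{equation}\label{prolong}
F(b,\eta)=-\frac{\sqrt{\zeta^-(a)-\tilde\eta}}{\pi}\int_{I(a)}\frac{F(a,\xi)\,d\xi}{\sqrt{\xi-\zeta^-(a)}\,(\xi-\tilde\eta)}.
\end{equation}
Everywhere else outside $\Lambda$ we put $F=0$. Using the principal branch of the root, define
\begin{equation}\label{K}
K(b,\zeta)=\frac{\sqrt{\zeta-\zeta^-}}{\pi}\int_{\zeta^-}^\infty\frac{F(b,\eta)\,d\eta}{\sqrt{\eta-\zeta^-}\,(\eta-\zeta)}.
\end{equation}
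Let $R$ be the principal value of \eqref{K} on $\Lambda$. Then $K(b,\zeta\pm i0)=R\pm iF$.

\begin{proposition}\label{prop:transfer}
The functions $R_1,\ldots,R_4$ are analytic on $C\setminus\{v_-,v_+\}$, and $R_2,R_3,R_4$ are analytic at $v_+$. They possess the following properties.
\begin{itemize}
\item[(a)] $\sigma_j$ exchanges $R_j$ and $R_{j+1}$. Furthermore, $\sigma_1$ fixes $R_3$ and $R_4$, $\sigma_2R_4=-R_4$, $\sigma_2R_1=R_1-2R_4$, and $\sigma_3$ changes the signs of $R_1$ and $R_2$.
\item[(b)] There are complex coordinates $\omega_\pm$ at $v_-$, independent of $H$, such that $R_4\pm iH$ is $\omega_\pm^{3/2}$ times a holomorphic function.
\item[(c)] $R_3+R_4$, $R_2-R_4$ and $R_1-R_4$ are analytic at $v_-$.
\item[(d)] The function $Y=R_1+R_2+R_3-R_4$ is coadmissible.
\end{itemize}
\end{proposition}

\begin{proof}
{\it Step 1: the vertex $v_-$.} Let $b$ be close to $c_-$ and write $\Phi^\pm=\Phi(b,\zeta^\pm,\zeta)$. We claim that
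\begin{equation}\label{K.local}
K(b,\zeta)=\sqrt{\zeta-\zeta^+}\,\Phi^+-\sqrt{\zeta-\zeta^-}\,\Phi^-.
\end{equation}
Indeed, put $\chi(\zeta)=\sqrt{(\zeta-\zeta^+)/(\zeta-\zeta^-)}$. The right hand side divided by $\sqrt{\zeta-\zeta^-}$ equals
$$
\int_\Gamma\frac{h(b,\eta)}{\sqrt{\eta-\zeta^+}}\,\frac{\chi(\zeta)-\chi(\eta)}{\eta-\zeta}\,d\eta.
$$
This function is holomorphic outside $I(b)$, vanishes at infinity and has the same jump on $I(b)$ as $K/\sqrt{\zeta-\zeta^-}$. So the claim follows from the Liouville theorem. The expression obtained for $K$ is antisymmetric in $\zeta^+,\zeta^-$. Hence, for $\zeta$ away from $\zeta^\pm(c_-)$, $K$ is $(b-c_-)^{3/2}$ times an analytic function.

Set $U_\pm=\sqrt{\zeta-\zeta^-}\mp i\sqrt{\zeta^+-\zeta}$, so that $U_+U_-=\zeta^+-\zeta^-$. By \eqref{K.local},
$$
R_4\pm iH=\frac{U_\pm}2\Big(U_\mp^2\,\frac{\Phi^+-\Phi^-}{\zeta^+-\zeta^-}-\Phi^+-\Phi^-\Big).
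$$
Up to a non-vanishing holomorphic factor, $\sqrt{(\zeta-\zeta^-)(\zeta^+-\zeta)}$ is the Vandermonde determinant $\Delta$ of $x_1,x_2,x_3$. Thus $U_\pm^2$ and the expression in brackets are holomorphic at $v_-$. The minimum of $x_4$ at $v_-$ is non-degenerate, so $x_4-c_-=\omega_+\omega_-$ for some complex conjugate coordinates $\omega_\pm$. Up to non-vanishing factors, $U_+^2U_-^2$ is $\omega_+^3\omega_-^3$, and $U_+^2-U_-^2$ is $\Delta$. The three branches of $\Delta=0$ have real tangents, so $U_+^2$ and $U_-^2$ have no common factor. Both vanish at $v_-$. After labelling the coordinates suitably, $U_\pm^2/\omega_\pm^3$ is therefore holomorphic and non-zero. This proves (b).

{\it Step 2: the points with $b\ne d_-$.} Recall the behaviour of a Cauchy integral at an end point $c$. If the density is $|\eta-c|^{\pm1/2}f(\eta)$ with analytic $f$, then the principal value is analytic at $c$. Beyond $c$ the integral is an analytic function plus a constant multiple of $|\zeta-c|^{\pm1/2}f(\zeta)$.

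It follows that $R$ is analytic for $b<d_-$, odd at $\zeta^-$ and even at $\zeta^+$. It also follows that, near $\eta=\zeta^+(b)$, the function \eqref{prolong} is the analytic continuation of $F|_\Lambda$ plus $\sqrt{\eta-\zeta^+}$ times an analytic function. Near $p(b)$ it is $(p(b)-\eta)^{3/2}$ times an analytic function, by Step 1. Consequently, $R$ is analytic on $\Lambda$ and odd at $\zeta^-$ for $b>d_-$ as well.

{\it Step 3: the passage through $b=d_-$.} Near $P$ the set $\Lambda$ consists of the three chambers $b=x_3$, $b=x_2$, $b=x_1$, and in each of them $P$ is the vertex $v_-$. Continue $Z=R_4+iH$ and $W=R_4-iH$ from the first chamber to the other two. Then $Z-W=2iF$.

Take a small disc $D$ centred at $\zeta^+(d_-)$, and let $b\neq d_-$ be close to $d_-$. By (b), $Z$ and $W$ can branch in $D$ only at the real points $\zeta^+(b)$ and $p(b)$. Let $\Omega$ be the continuation of $W$ in the upper half of $D$, and the continuation of $Z$ in the lower half. We show that $K+\Omega$ is holomorphic in $D$. This function is bounded near the two branch points, and on $I(b)$ the jumps of $K$ and $\Omega$ cancel.

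If $b<d_-$, the point $(b,\zeta^+)$ lies on the side $x_1=x_2$ of the first chamber. There $\eta-\zeta^+(b)$ and $\tilde\eta-\zeta^+(a)$ have simple zeros and equal signs. By \eqref{K.local}, both boundary values of $\Omega$ to the right of $\zeta^+(b)$ equal
$$
-\sqrt{\tilde\eta-\zeta^+(a)}\;\Phi(a,\zeta^+(a),\tilde\eta)-\sqrt{\tilde\eta-\zeta^-(a)}\;\Phi(a,\zeta^-(a),\tilde\eta).
$$
This is symmetric in $\zeta^\pm(a)$, hence analytic at $a=c_-$. So $\Omega$, like $K$, has no jump to the right of $\zeta^+(b)$. Near $\partial D$ both halves of $\Omega$ are analytic in $b$ at $d_-$. Therefore $\Omega$ has no jump to the right of $p(b)$ for $b>d_-$ either.

If $b>d_-$, the point $(b,\zeta^+)$ lies on the side $x_2=x_3$ of the third chamber. The continuations of $Z$ and $W$ to this chamber are
$$
\sigma_1\sigma_2(R_4\pm iH)=-(R_4\pm iH).
$$
Now $\eta-\zeta^+(b)$ and $\tilde\eta-\zeta^-(a)$ have opposite signs. Hence $\Omega(\eta\pm i0)=-K(a,\tilde\eta\mp i0)$ on $(\zeta^+,p)$. By \eqref{prolong}, the jump of $\Omega$ is $-2iF$, and it cancels that of $K$.

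Thus $K+\Omega$ is holomorphic in $D$. Comparing jumps, we see that
$$
\sqrt{\zeta-\zeta^-}\left(\frac1\pi\int_{I(b)\setminus D}\frac{F\,d\eta}{\sqrt{\eta-\zeta^-}\,(\eta-\zeta)}+\frac1{2\pi i}\int_{\partial D}\frac{\Omega\,d\eta}{\sqrt{\eta-\zeta^-}\,(\eta-\zeta)}\right)
$$
equals $K$ outside $D$ and $K+\Omega$ inside. This expression is analytic in $b$ at $d_-$. Since $D$ is arbitrarily small, $R$ is analytic on $\Lambda\setminus\{P\}$. Together with Step 2 this gives the analyticity assertions and all relations in (a), apart from the one for $\sigma_2R_1$.

In the first chamber $K+\Omega$ equals $G:=R_3+R_4$. So $G$ is analytic at $v_-$, and so are $\sigma_2G=R_2-R_4$ and $\sigma_1\sigma_2G=R_1-R_4$. This is (c). Since $G$ is symmetric in $x_1,x_2$, the function $\sigma_1\sigma_2G$ is symmetric in $x_2,x_3$. This completes the proof of (a).

{\it Step 4: the vertex $v_+$.} By (a) and (c), $Y$ has the mirror of property (i). Let $D$ now be a small disc centred at $\zeta^\pm(c_+)$, let $\eta_0$ be its rightmost point, and let $b=x_1$ be close to $c_+$. The functions $H$ and $\Theta=R_2+R_3-R_4$ are analytic at $v_+$, so as functions of $\zeta\in D$ they can branch only at $\zeta^\pm$. The formula
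$$
Y=K\pm iH+\Theta
$$
continues $Y$ to the upper and the lower half of $D$, and each continuation is analytic up to the real axis outside $I(b)$. Since $\sigma_2Y=Y$ and $\sigma_3Y=-Y$, the function $Y/\sqrt{\zeta-\zeta^-}$ is holomorphic in a neighbourhood of $I(b)$. Hence it is holomorphic in $D$. We apply the Cauchy formula and, in the term with $K$, move the contour to infinity. As a result,
$$
\frac{Y}{\sqrt{\zeta-\zeta^-}}=\frac1{2\pi i}\int_{\partial D}\frac{(\Theta\pm iH)\,d\eta}{\sqrt{\eta-\zeta^-}\,(\eta-\zeta)}+\frac1\pi\int_{\eta_0}^{p(b)}\frac{F\,d\eta}{\sqrt{\eta-\zeta^-}\,(\eta-\zeta)}.
$$
The function $F$ changes its sign around $p(b)$. So the last piece of the second integral is one half of the integral over a fixed circle around $p(c_+)$. After this replacement the contours are fixed and the densities are holomorphic in $b$ near $c_+$. This is the mirror of (ii).
\end{proof}

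The proof has used only those properties of $\Sigma$ which hold together with their mirrors. So the mirror of the proposition is also true. It attaches to a coadmissible $Y$ the function $F$ with $F_1=F_2=F_3=Y$, $F_4=-Y$. For $b<d_+$ this function is prolonged to the left as far as $\varphi_b(c_+)$, and we note that $\varphi_b(c_+)>0$ for such $b$. The mirror of \eqref{K} is
\begin{equation}\label{K.mirror}
K^*(b,\zeta)=\frac{\sqrt{\zeta^+-\zeta}}{\pi}\int_0^{\zeta^+}\frac{F(b,\eta)\,d\eta}{\sqrt{\zeta^+-\eta}\,(\zeta-\eta)},\qquad K^*(b,\zeta\pm i0)=S\mp iF,
\end{equation}
and $H'=S_4+S_3+S_2-S_1$ is admissible.

Starting from $H_0$, we obtain a sequence
$$
H_0\mapsto Y_0\mapsto H_1\mapsto Y_1\mapsto H_2\mapsto\cdots
$$
in which both maps are linear. We write $H,R_j,Y,S_j$ for the functions of one level $n$, and mark those of level $n+1$ by a prime.

\section{Linear independence}\label{sec:indep}
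\begin{proposition}\label{prop:indep}
For every $L$ the functions $H_1,\ldots,H_L$ are linearly independent on $C$ if $T$ is sufficiently small.
\end{proposition}

The proof rests on three lemmas. The first one gives the leading term of $Y_0$.

\begin{lemma}\label{lem:Y0}
Let $(x_2,x_3,x_4)=\eps(\xi_2,\xi_3,\xi_4)$, where $\xi_2\ge\xi_3\ge\xi_4$ stay in a compact subset of $(0,\infty)$. Then, uniformly as $\eps\to0$,
$$
Y_0(x)=-6\sqrt{\zeta_1(x)-\zeta^-(x_1)}+o(\eps).
$$
\end{lemma}

\begin{proof}
For $H_0$ the proof of \eqref{K.local} applies to all $b<b_0$, and $\Phi^\pm=2+O(b)$ by Lemma~\ref{lem:base}. Near $(1,0,0,0)$ the difference $\zeta_4(x)-\zeta^-(x_4)$ is holomorphic in $x_2+x_3$, $\sqrt{x_2x_3}$ and $x_4$. It vanishes for $x_2=x_3$, and its linear part is $x_2+x_3-2\sqrt{x_2x_3}$. Therefore,
\begin{equation}\label{sqrt}
\zeta_4(x)-\zeta^-(x_4)=(\sqrt{x_2}-\sqrt{x_3})^2\big(1+O(|x_2|+|x_3|+|x_4|)\big).
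\end{equation}
This gives $R_4=-2(\sqrt{x_2}-\sqrt{x_3})+O(\eps^{3/2})$. Treating $R_2$ and $R_3$ in the same way, we get
\begin{equation}\label{Theta}
R_2+R_3-R_4=-4(\sqrt{x_3}-\sqrt{x_4})+O(\eps^{3/2}).
\end{equation}

To evaluate $R_1$, put $b=x_1$ and $\zeta=\zeta_1(x)$. For $\eta>\zeta^-$ let $y_2,y_3,y_4$ be the roots of $\varphi_b(y)=\eta$, in decreasing order on $I(b)$. For $\eta>\zeta^+$ the roots $y_2,y_3$ are complex conjugate, of modulus at most $\sqrt\eta$. We compare $F(b,\eta)$ with
$$
F_*(\eta)=-H_0(x)+2|\sqrt{y_2}-\sqrt{y_3}|\,{\bf 1}\{\eta>\zeta^+\}.
$$
A constant density has principal value zero in \eqref{K}. Furthermore, $y_2$ is holomorphic in $\eta\notin[\zeta^+,\infty)$. Hence so is
$$
(\sqrt{y_3}-\sqrt{y_4})^2=1-b-y_2-2\sqrt{T/(by_2)},
$$
whose only zero is a simple one at $\zeta^-$. The function $\sqrt{y_3}-\sqrt{y_4}$ is $O(|\eta|^{1/4})$, and its jump on $(\zeta^+,\infty)$ is $i|\sqrt{y_2}-\sqrt{y_3}|$. So the principal value of \eqref{K} with the density $F_*$ is $4(\sqrt{x_3}-\sqrt{x_4})$. This cancels the main term in \eqref{Theta}. Writing $E=F-F_*$, we obtain
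$$
Y_0(x)=\frac{\sqrt{\zeta-\zeta^-}}\pi\int_{\zeta^-}^\infty\frac{E(\eta)\,d\eta}{\sqrt{\eta-\zeta^-}\,(\eta-\zeta)}+O(\eps^{3/2}).
$$

By \eqref{prolong} and \eqref{K.local}, for $\zeta^-<\eta<p(b)$ we have, with $a=y_4$,
\begin{equation}\label{F.explicit}
F(b,\eta)=-\sqrt{\zeta^+(a)-\tilde\eta}\;\Phi^++\sqrt{\zeta^-(a)-\tilde\eta}\;\Phi^-\,{\bf 1}\{\eta>\zeta^+(b)\}.
\end{equation}
For small $\eta$ the first term is $-H_0(b,y_2,y_3,y_4)$, which is Lipschitz in $\eta$. To the second term we apply \eqref{sqrt}. Recalling that the roots of a cubic are H\"older continuous with exponent $1/3$, we get
$$
|E(\eta)|\le\begin{cases}
C\eps^{3/2}\big(|\eta-\zeta|/\eps^2\big)^{1/3},&\eta\le2\zeta^+,\\
C\min(\eta^{3/4},\eta^{1/4}),&\eta>2\zeta^+.
\end{cases}
$$
Since $\zeta^+$ is of order $\eps^2$, the first range contributes $O(\eps^{3/2})$ to $Y_0$. By dominated convergence, the integral over the second range tends to $J=\int_0^\infty E_0(\eta)\eta^{-3/2}d\eta$, where $E_0=\lim E$.

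It remains to show that $J=-6\pi$. As $\eps\to0$ we have $F_*\to-1+2\sqrt2\,\eta^{1/4}$ and $p(b)\to1/27$, while $a\to0$, $T/a\to\eta$ and $\tilde\eta\to\eta$. Write $\eta=m^2(1-2m)$. Then $\zeta^\pm(a)-\tilde\eta\to2m(1-m)^2$, where $m\in(0,1/3)$ for $\zeta^-$ and $m\in(1/3,1/2)$ for $\zeta^+$. Substituting $m=v/2$, we find that the Mellin transform of the limit of \eqref{F.explicit} is
$$
\int_0^{1/27}(\lim F)\,\eta^{z-1}d\eta=4^{-z}\int_0^1(4-8v+3v^2)\,v^{2z-1/2}(1-v)^{z-1}dv,\qquad z>0.
$$
The integral $J$ is the value of its analytic continuation at $z=-1/2$. In terms of the Beta function,
$$
J=8\,{\rm B}(-\tfrac12,-\tfrac12)-16\,{\rm B}(\tfrac12,-\tfrac12)+6\,{\rm B}(\tfrac32,-\tfrac12)=0-0-6\pi.\qedhere
$$
\end{proof}

The functions $H,R_j,Y,S_j$ of all levels are constructible on $\mathcal C$. This follows by induction from \eqref{prolong}, \eqref{K} and their mirrors, because a principal value becomes an absolutely convergent integral plus a logarithmic term when the value of the density at $\zeta$ is subtracted. The function
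\begin{equation}\label{M}
M(x)=\int_0^{\zeta_4(x)}F(x_4,\eta)\,d\eta,
\end{equation}
where $F$ is the density in \eqref{K.mirror} belonging to $Y_0$, is constructible as well.

Apply Lemma~\ref{lem:puiseux} to $M$ and to the functions of levels at most $L$. Their expansions continue them along every path in a punctured polydisc in the variables $u_j$. Let $\alpha$ and $\gamma$ be the operators of continuation along the loops
$$
\alpha:\ (x_3,x_4)\mapsto(e^{2\pi i}x_3,e^{-2\pi i}x_4),\qquad
\gamma:\ (x_2,x_3)\mapsto(e^{2\pi i}x_2,e^{-2\pi i}x_3),
$$
and put $\beta=\alpha\gamma$. These operators commute.

\begin{lemma}\label{lem:relations}
At every level below $L$,
\begin{gather}
(\alpha-1)(S_2-S_1)=0,\notag\\
(\beta-1)S_3=i(\beta+1)Y,\qquad(\gamma-1)S_4=-i(\gamma+1)Y,\label{rel.S}\\
(\alpha-1)(\beta-1)(\gamma-1)H'=-2i\gamma(\alpha-1)^2Y,\label{rel.Y}\\
(\beta^2-1)(\gamma^2-1)(\alpha^2-1)H'=-4\gamma^2(\alpha-1)^2(\alpha^2-1)H.\label{rel.H}
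\end{gather}
\end{lemma}

\begin{proof}
Take a real point at which the $u_j$ are very small, so that $x_4\ll x_3\ll x_2\ll1$. Keep $T$ and $x_j$ fixed, and move $\zeta_j$ once counterclockwise along a circle centred at zero. Among the other three coordinates the largest is almost constant, the middle one is almost proportional to $\zeta_j$, and the smallest one to $1/\zeta_j$. So this loop stays in the polydisc. It represents $\alpha,\alpha,\beta,\gamma$ for $j=1,2,3,4$. Denote this operator by $\lambda_j$.

The densities in \eqref{K} and \eqref{K.mirror} vanish on the negative half-line. Along the circle $\sqrt{\zeta-\zeta^-}$ changes its sign, while $\sqrt{\zeta^+-\zeta}$ does not. Therefore, with the respective functions $F$,
$$
\lambda_j(R_j+iF_j)=-(R_j-iF_j),\qquad\lambda_j(S_j-iF_j)=S_j+iF_j.
$$
The second equality gives the three relations for the $S_j$. Since $\beta-\gamma=\gamma(\alpha-1)$, they imply \eqref{rel.Y}. The first equality gives $(\alpha+1)(R_1+R_2)=0$ and
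$$
(\beta+1)R_3=-i(\beta-1)H,\qquad(\gamma+1)R_4=-i(\gamma-1)H.
$$
Hence $(\alpha+1)(\beta+1)(\gamma+1)Y=-2i\gamma(\alpha^2-1)H$. Combining this with \eqref{rel.Y}, we obtain \eqref{rel.H}.
\end{proof}

\begin{lemma}\label{lem:log}
For every $k\ge1$ one has $(\alpha-1)^k(\alpha+1)H_1\ne0$.
\end{lemma}

\begin{proof}
Suppose that $\Pi=(\alpha-1)^k(\alpha+1)$ annihilates $H_1$. We work at level zero and increase $k$ when necessary. By \eqref{rel.Y}, $\Pi Y_0=0$. Then $\Pi S_4=-\Pi S_3$, and by \eqref{rel.S} this function is fixed by $\gamma$ and $\beta$, hence by $\alpha$. So we may assume that $\Pi S_4=0$ as well.

By the Cauchy theorem, $2iM$ is the integral of $K^*(x_4,\zeta)$ over the circle $|\zeta|=\zeta_4(x)$, on which $K^*$ is the continuation of $S_4+iY_0$. The operator $\alpha$ can be realised by turning $x_4$ with $\zeta_4$ and $T$ fixed. Consequently, $\Pi M=0$.

We now find the leading term of $M$ in the scaling of Lemma~\ref{lem:Y0}. Put $\theta=\xi_2\xi_3\xi_4$ and $s_0=\xi_2+\xi_3+\xi_4$. In \eqref{M} write $1-\eps s$ for the largest positive root of $\varphi_{x_4}(y)=\eta$. Then $d\eta\sim\eps\,ds$, and in the limit $s$ runs from $3\theta^{1/3}$ to $s_0$. After division by $\eps$, the three small coordinates have in the limit sum $s$ and product $\theta$, and one of them is $\xi_4$.

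A cubic with this sum and product has the double root $m$ if $s=2m+\theta/m^2$. The two positive solutions $m^-<\theta^{1/3}<m^+$ correspond to $\zeta^-$ and $\zeta^+$, and the critical value is $m^2+2\theta/m$. The second symmetric function of our three coordinates is $\xi_4(s-\xi_4)+\theta/\xi_4$. The difference of these two numbers is $w(m)^2$, where
$$
w(m)=\frac{m-\xi_4}{m}\sqrt{m_*^2-m^2},\qquad m_*=\sqrt{\theta/\xi_4}.
$$
In our range $m^-\ge\xi_4$. For $s>2m_*+\xi_4$ the coordinates are real, and $F/\eps=-Y_0/\eps\to6w(m^-)$ by Lemma~\ref{lem:Y0}. For smaller $s$ the density is given by the mirror of \eqref{prolong}, whose kernel has total mass at most one. Using Lemma~\ref{lem:Y0} and the identity
$$
\frac{\sqrt{\zeta-\zeta^+}}\pi\int_{\zeta^-}^{\zeta^+}\sqrt{\frac{\eta-\zeta^-}{\zeta^+-\eta}}\,\frac{d\eta}{\zeta-\eta}=\sqrt{\zeta-\zeta^-}-\sqrt{\zeta-\zeta^+},\qquad\zeta>\zeta^+,
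$$
we see that $F/\eps$ converges there boundedly to $6w(m^-)-6w(m^+)$. Passing to the variable $m$ and writing $m_0=m^-(s_0)$, we obtain
$$
\frac M{\eps^2}\to M_0=-6\int_{m_0}^{m_*}w(m)\Big(2-\frac{2\theta}{m^3}\Big)dm.
$$
The residue of the integrand at $m=0$ is $-2\xi_4m_*+\theta/m_*=-\sqrt{\theta\xi_4}$. The substitution $m=m_*v$ now shows that, for fixed $s_0$ and $\theta$,
$$
M_0=-3\sqrt{\theta\xi_4}\,\log\xi_4+\big(\text{a Laurent series in }\sqrt{\xi_4}\big).
$$
The operator $\alpha$ turns $\xi_4$ once around zero with $s_0,\theta$ fixed. So $\Pi$ annihilates the Laurent series, but not the first term, and $\Pi M_0\ne0$.

On the other hand, take $\xi_2=1$. Then $M_0$ is the coefficient of $x_2^2$ in the expansion of $M$ in powers of $x_2$ and $\log x_2$, and $\alpha$ acts on each coefficient separately. This contradicts $\Pi M=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:indep}]
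Put $\mathcal D=(\beta^2-1)(\gamma^2-1)$. The function $H_0$ is holomorphic at $(1,0,0,0)$, so $(\alpha^2-1)H_0=0$. Iterating \eqref{rel.H}, we get, for $n<l\le L$,
$$
\mathcal D^{l-1}(\alpha^2-1)H_n=0,
$$
whereas
$$
f_l:=\mathcal D^{l-1}(\alpha^2-1)H_l=(-4\gamma^2)^{l-1}(\alpha-1)^{2l-1}(\alpha+1)H_1
$$
is non-zero by Lemma~\ref{lem:log}. Fix ratios $x_3/x_2$ and $x_4/x_3$ for which the expansions of $f_1,\ldots,f_L$ in $x_2$ are non-zero. Then none of these functions vanishes for small $x_2$, and every small $T$ is attained at such a point.

Suppose that for such a $T$ some $H_l$ is a linear combination of $H_1,\ldots,H_{l-1}$ on $C$. The loops in the proof of Lemma~\ref{lem:relations} keep $T$ fixed. So we may apply $\mathcal D^{l-1}(\alpha^2-1)$ to this relation, and we get $f_l=0$ at the chosen point. This is a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
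Fix $T$, and let $\mathcal V$ be the complex linear span of the functions $H,R_j,Y,S_j$ of all levels. We regard its elements as functions of $(e_2,e_3)$. Then $\sigma_j$ is the analytic continuation along a small loop around the corresponding side of $C$. Let $\mu$ be the continuation along a small loop near $v_-$ which goes once around $\omega_+=0$ and not around $\omega_-=0$. Put
$$
\rho=\sigma_1\sigma_3,\qquad g=\mu\rho\mu\rho.
$$
Let $g^*$ be the mirror of $g$, and put $\hat g=\sigma_2g^*\sigma_2$. Finally, let $G_n$ be the function $G=R_3+R_4$ of level $n$.

\begin{lemma}\label{lem:unipotent}
The operators $N=g-1$ and $\hat N=\hat g-1$ act on $\mathcal V$, and
$$
N^3=\hat N^3=0,\qquad NH_0=-iG_0,\qquad N^2\hat N^2G_n=-4G_{n+1}.
$$
\end{lemma}

\begin{proof}
Put $Z=R_4+iH$. By Proposition~\ref{prop:transfer} and its mirror, $\mu$ fixes the functions $G$, $R_2-R_4$, $R_1-R_4$, $S_1$, $S_2$, $S_3$, which are analytic at $v_-$. Furthermore,
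$$
\mu Z=-Z,\qquad\mu H=H+iZ,\qquad\mu S_4=S_4+iZ',
$$
where the last equality follows from $S_4=H'+S_1-S_2-S_3$. The operator $\rho$ changes the sign of $H$ and performs the exchanges
$$
R_3\leftrightarrow R_4,\qquad R_1\leftrightarrow-R_2,\qquad S_1\leftrightarrow S_2,\qquad S_3\leftrightarrow-S_4.
$$
In particular, $\rho Z=G-Z$. It follows that $g$ fixes $G$, $R_2-R_4$, $R_1-R_4$, $S_1$, $S_2$, and that
$$
gH=H-iG,\qquad gZ=Z+2G,\qquad gS_3=S_3-iG'-iZ'.
$$
The functions listed here, taken at all levels, span $\mathcal V$. Hence $N^3=0$ and
$$
N^2(S_3-S_1)=-2iG'.
$$
The mirror computation, in which $g^*$ fixes every $H_n$, gives $(g^*-1)^3=0$ and
$$
(g^*-1)^2(R_2-R_4)=-2i(S_1+S_2).
$$
Since $\sigma_2G=R_2-R_4$ and $\sigma_2(S_1+S_2)=S_3-S_1$, we get $\hat N^2G=-2i(S_3-S_1)$. This completes the proof.
\end{proof}

Assume now that the theorem is false. Take $r$ from Lemma~\ref{lem:trdeg}, and let $T$ lie outside the exceptional finite set.

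By Lemma~\ref{lem:unipotent}, $g^k=1+kN+\binom k2N^2$ is a polynomial in $k$, and so is $\hat g^k$. We use these polynomials to define the powers for complex $k$. The functions
\begin{equation}\label{family}
g^{k_n}\hat g^{\,l_n}\cdots g^{k_1}\hat g^{\,l_1}H_0,\qquad k_j,l_j\in\C,
\end{equation}
span a space $\mathcal V_n$ of dimension at most $9^n$. Let $\mathcal X_n$ be the Zariski closure of the set \eqref{family} in $\mathcal V_n$. These varieties are irreducible, and $\{H_0\}=\mathcal X_0\subset\mathcal X_1\subset\cdots$.

We claim that $\dim\mathcal X_n\le r$. Let $Jf(e)$ be the vector of all partial derivatives of $f$ at $e=(e_2,e_3)$ up to a fixed order. We choose this order so large that $f\mapsto Jf(e)$ is injective on $\mathcal V_n$ for all $e$ in a small open set $U\subset\C^2$. By Lemma~\ref{lem:trdeg}, the Zariski closure $\mathcal Z$ of $\{(e,JH_0(e)):e\in U\}$ has dimension at most $r+2$.

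If $k_j,l_j$ are non-negative integers then the function $f$ in \eqref{family} is an analytic continuation of $H_0$. So it satisfies every algebraic differential equation which $H_0$ satisfies, that is, $(e,Jf(e))\in\mathcal Z$. For fixed $e$ this condition is polynomial in $k_j,l_j$. Therefore it holds for all complex $k_j,l_j$, and then for all $f\in\mathcal X_n$. Thus $(e,f)\mapsto(e,Jf(e))$ is an injective holomorphic map of $U\times\mathcal X_n$ into $\mathcal Z$, and the claim follows.

A strictly increasing chain of irreducible varieties has strictly increasing dimensions. Hence $\mathcal X_n=\mathcal X_{n+1}$ for some $n\le r$. Then $\mathcal V_n$ is invariant under $g$ and $\hat g$. By Lemma~\ref{lem:unipotent}, it contains $G_l$ for every $l\ge0$. So there is a non-trivial relation
$$
\sum_{l=0}^{9^r}a_lG_l=0.
$$
Applying $1+\sigma_2+\sigma_1\sigma_2$, we get $\sum a_lY_l=0$. Since the map $Y\mapsto H'$ is linear, $\sum a_lH_{l+1}=0$. Thus $H_1,\ldots,H_{9^r+1}$ are linearly dependent for all but finitely many $T$. This contradicts Proposition~\ref{prop:indep}, and the theorem is proved.

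\section{Proofs of Corollaries~\ref{cor:exit} and \ref{cor:dim}}
In dimension $d$ give the diagonal step the weight $w_0=tz_1\cdots z_d$, and the other steps the weights $w_j=t/z_j$. The generating function becomes a power series $\mathcal Q_d(w_0,\ldots,w_d)$. This change of variables is algebraic, and
$$
t\partial_t=\sum_{j=0}^dw_j\partial_{w_j},\qquad z_1\partial_{z_1}=w_0\partial_{w_0}-w_1\partial_{w_1}.
$$

\begin{proof}[Proof of Corollary~\ref{cor:exit}]
We have $\sum_n\pr(\tau>n)s^n=\mathcal Q_3(sx)$. The coefficients of an algebraic differential equation for this series solve a linear system over $\mathbb Q(x_2,x_3,x_4)$. So, if there is an equation, then there is one with coefficients in $\mathbb Q[x_2,x_3,x_4]$. By algebraic independence it holds identically in $x$. Putting $w=sx$, so that $s\partial_s=t\partial_t$, we obtain an equation for $Q$ in the variable $t$. This contradicts Theorem~\ref{thm:main}.
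\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dim}]
By symmetry it suffices to consider the variables $t$ and $z_1$. For $d\ge4$ both fields above are tangent to the hyperplane $w_d=0$, on which $\mathcal Q_d=\mathcal Q_{d-1}$. Given an equation for $\mathcal Q_d$ along one of them, divide it by the largest possible power of $w_d$ and put $w_d=0$. This gives a non-trivial equation of the same kind for $\mathcal Q_{d-1}$. After $d-3$ steps we contradict Theorem~\ref{thm:main}.
\end{proof}

\end{document}
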